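\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb}

\def\P{{\mathbf P}}
\def\E{{\mathbf E}}
\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\CE{{\mathcal E}}
\def\tO{{\widetilde O}}
\def\eps{\varepsilon}
\def\dtr{\operatorname{det}_{\rm trunc}}
\def\vol{\operatorname{vol}}
\def\diag{\operatorname{diag}}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{question}[subsection]{Question}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\begin{document}
\title[Anti-concentration of symmetric determinants]{Anti-concentration of symmetric determinants, spanning tree counts and graph spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the determinant of a random symmetric sign matrix of order $n$ takes any given non-zero value with probability at most $(C/\sqrt n)^n$, and that the number of spanning trees of $G(n,1/2)$ takes any given non-zero value with probability at most $(C/n)^n$. Both bounds are optimal apart from the constant $C$.

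We also show that $G(n,1/2)$ has any given spectrum with probability at most $\exp(-n^{1+c})$. All three results follow from one inequality, which holds for arbitrary symmetric integer shifts of moderate size.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Xi_n$ be the random symmetric $n\times n$ matrix whose entries on and above the diagonal are independent uniform signs, and let $A$ be the adjacency matrix of the random graph $G(n,1/2)$. Throughout, $n$ is sufficiently large, $c$ and $C$ denote positive absolute constants, and logarithms are to base two.

Motivated by determinant estimators for the permanent, Costello and Vu \cite{CV} asked how a random determinant is distributed. On the logarithmic scale this is now well understood: $\log|\det|$ obeys a central limit theorem both for matrices with iid entries \cite{NV} and for Wigner matrices \cite{BM}. However, the determinant of a sign matrix is an integer with about $\frac12 n\log n$ binary digits, and these theorems only describe the number of digits. We study the distribution at the finest scale.

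\begin{question}
How likely is a random determinant to take a prescribed value?
\end{question}

For the value zero this is the singularity problem, and the answer is exponentially small. For sign matrices with independent entries, see Kahn, Koml\'os and Szemer\'edi \cite{KKS}, Tikhomirov \cite{Tik}, and Hu, Song and Wu \cite{HSW}. The symmetric problem has been consistently harder. Costello, Tao and Vu \cite{CTV} proved that $\P(\det\Xi_n=0)=o(1)$, and Campos, Jenssen, Michelen and Sahasrabudhe \cite{CJMS} obtained an exponential bound. The exact rate for biased signs is given in \cite{OAI}.

Zero is special, because two equal rows suffice to produce it. Non-zero values are expected to be far less likely. Following a suggestion of Kalai, Vu \cite[Section 6]{Vu} posed the problem of proving this for the sign matrix with independent entries, for which he conjectured the bound $n^{-(1/2+o(1))n}$, and for other random determinants; see also \cite{Sah}. The bounds recorded in these surveys are exponential. We solve the problem for symmetric matrices.

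\begin{theorem}\label{thm:main}
For every $x\neq0$,
\[
\P(\det \Xi_n=x)\le (C/\sqrt n)^n .
\]
The same bound holds for $\P(\det(M_0+A)=x)$, where $M_0$ is any fixed symmetric integer matrix with entries of absolute value at most $n$.
\end{theorem}

Only the constant can be improved. Indeed, $\det\Xi_n$ is an integer of absolute value at most $n^{n/2}$ and is non-zero with high probability, so some non-zero value has probability at least $\frac14n^{-n/2}$.

Theorem \ref{thm:main} is a special case of Theorem \ref{thm:general} below. That theorem allows much larger shifts, as well as a diagonal which depends on the degrees, and its bound improves as the singular values of the matrix grow. These features lead to the applications in the next section.

\section{Spanning trees and spectra}

By Kirchhoff's theorem, the number of spanning trees of a graph is a symmetric determinant. It is at most $n^{n-2}$ for a graph with $n$ vertices. For $G(n,1/2)$ it vanishes with probability at least $2^{1-n}$, because a vertex may be isolated. We show that the rest of its distribution is as spread out as the range permits, up to a factor $C^n$.

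\begin{theorem}\label{thm:trees}
For every $x\ge1$, the probability that $G(n,1/2)$ has exactly $x$ spanning trees is at most $(C/n)^n$.
\end{theorem}

Sedl\'a\v cek \cite{Sed} asked how many different numbers of spanning trees occur among simple graphs on $n$ vertices. Exponential lower bounds were obtained through explicit constructions by Chan, Kontorovich and Pak \cite{CKP} and by Alon, Buci\'c and Gishboliner \cite{ABG}. Theorem \ref{thm:trees} shows that the answer is at least $(cn)^n$. Moreover, this many values occur in every family which contains half of all graphs.

Our second application concerns the whole characteristic polynomial. It is conjectured that almost all graphs are determined by their spectrum; see \cite{DH}, and \cite{KK} for recent progress. A basic related problem is to bound the size of a family of cospectral graphs. Costello and Williams \cite{CW} showed that graphs with integer eigenvalues make up a proportion at most $2^{-cn^{3/2}}$ of all graphs, by exploiting eigenvalues of high multiplicity. We are not aware of an earlier superexponential bound that applies to every spectrum.

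\begin{theorem}\label{thm:spectra}
For every polynomial $f$, the probability that the adjacency matrix of $G(n,1/2)$ has characteristic polynomial $f$ is at most $\exp(-n^{1+c})$. The same holds for the Laplacian.
\end{theorem}

Unlike the previous two bounds, this one is presumably not sharp. We expect the true exponent to be of order $n^2$.

\section{The main ideas}

Bounds for the singularity probability usually condition on all but a bounded number of rows and then apply a Littlewood--Offord inequality. Only $O(n)$ random bits remain at that point, so such an argument cannot give a bound below $2^{-O(n)}$. We instead study the amount of information contained in a principal block of the inverse matrix. It is convenient to measure information by Kolmogorov complexity, as in the incompressibility method \cite{LV}, because this lets us work with a single matrix taken from a very unlikely event.

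Let $M$ be our matrix, and let $2^h$ be the product of its singular values exceeding one. For a typical adjacency matrix, $h\approx\frac12n\log n$. Write $G_J$ for the $J\times J$ block of $M^{-1}$. A lattice point count shows that adding one index to $J$ typically adds at most about $h$ bits to $G_J$. The proof has two main ingredients.

The first is that this upper bound is attained on average, for blocks of order up to $n^{0.9}$. The new information carried by an index $l$ is $(M^{-1}e_l)_J$. If we instead border $M$ by a new column $z$, the new information is $(M^{-1}z)_J$. Both are values of the same linear map. Consider $\mu=O(\log n)$ new columns. Their combination with coefficients $1,2,4,\dots$ ranges over a large box, and its image carries $h$ bits. Switchings which preserve this combination reveal as much information as $\mu-1$ old indices. Thus, by adding $\mu$ new vertices to the block and dropping $\mu-1$ old ones, we gain $h$ bits. This argument is inspired by Ruzsa's sumset inequalities, their entropy versions \cite{Tao}, and Bukh's treatment of sums of dilates \cite{Bukh}.

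The second ingredient is that a likely value of the determinant would let us compress some of this information. If $\P(\det M=x)=2^{-\delta}$, then we can change the entries in a corner of $M$ and obtain another matrix with determinant $x$, at a net cost of $\delta$ bits. The equality of the two determinants is a quadratic equation for the last column of the block. We show that, together with some side conditions, it has few solutions. Since that column carries $h$ bits, $\delta$ must be at least about $h$.

Both steps need bounds on the small singular values and the torsion of rectangular submatrices, valid outside an event of superexponentially small probability. We obtain them from restricted invertibility \cite{SS} and from dissociated sets, which we use much as in inverse Littlewood--Offord theory \cite{TV}.

\section{A more general theorem and the main lemmas}

As in \cite{FRZ,CV}, we use a truncated determinant. If $N$ has singular values $\sigma_i$, put
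\[
\dtr N=\prod_i\max\{\sigma_i,1\},\qquad h(N)=\log\dtr N .
\]

\begin{theorem}\label{thm:general}
There is an absolute constant $c_0>0$ with the following property. Let $Z$ be an integer with $n\le Z\le 2^{n^{c_0}}$, let $M_0$ be a symmetric integer matrix with entries of absolute value at most $Z$, and let $\kappa\in\{0,1\}$. Set
\[
M=M_0+A-\kappa\diag(A\mathbf 1).
\]
Then for every $x\ne0$,
\[
\E\big(\dtr M\cdot \mathbf 1_{\det M=x}\big)\le Z^{Cn/\log n}.
\]
\end{theorem}

We fix the following parameters:
\[
b=\lceil\log Z\rceil,\quad s=b^4,\quad r=\lceil b^2n^{0.1}\rceil,\quad w=\lceil n^{0.8}\rceil,\quad a=s\lceil n^{0.9}/s\rceil,\quad n_0=n-9ab .
\]
The notation $\tO$ hides a bounded power of $b$. We take $c_0$ so small that all such powers are at most $n^{0.01}$. We identify a graph with its adjacency matrix. Vectors indexed by a subset of $[n]$ are extended by zero, $|\cdot|$ is the Euclidean norm, and the norm of a matrix is its operator norm.

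The entries of $M$ are at most $2Z$ in absolute value. Hence $\|M\|\le Z^3$, every minor is at most $Z^{3n}$, and $h(M)\le3nb$. By interlacing, a principal submatrix $N$ of order $t$ satisfies
\begin{equation}\label{eqn:interlace}
h(M)-6b(n-t)\le h(N)\le h(M).
\end{equation}

We call an integer matrix $B$ \emph{$\gamma$-injective} if $|B\theta|\ge|\theta|/\gamma$ for all real $\theta$, and there is a positive integer $q\le\gamma$ such that $q\theta$ is integral whenever $B\theta$ is integral. The constants $c_1<1$ and $C_1$ below are chosen in Section \ref{sec:regular}. We put $g=\lceil (n/c_1)^{2/3}\rceil$.

\begin{definition}
The graph $A$ is \textbf{good} if the following two conditions hold.
\begin{itemize}
\item[(G1)] In every principal submatrix of $M$, the $i$th smallest singular value is at least $c_1i^{3/2}/n$ for all $i\ge n^{2/3}$, and the corank modulo each prime is at most $g$. In particular, at most $g$ singular values are less than one.
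\item[(G2)] Let $P\subset Q\subset[n]$ with $|Q\setminus P|\ge w$. Let $B$ be obtained from the $Q\times P$ submatrix of $M$ by appending $m\le g$ integer columns with entries of absolute value at most $Z^4$. If the columns of $B$ are independent, then $B$ is $\gamma$-injective with $\log\gamma=C_1(m+1)nb^2/|Q\setminus P|$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lemma:regular}
The graph $A$ is good with probability at least $1-Z^{-4n}$.
\end{lemma}

We will alter the edges which leave a fixed set $R$ of $w$ vertices. The next definition says that the resulting changes in $s$ columns almost always detect both the denominator and the norm of $M^{-1}$. Put $\gamma_0=2^{\lceil n^{0.2}\rceil}$.

\begin{definition}\label{def:generic}
Suppose that $M$ is non-singular, and let $\ell$ be the least common denominator of the entries of $M^{-1}$. Let $I$ be a set of $s$ vertices outside $R$. For $D\in\{0,1\}^{R\times I}$, put
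\[
y_l=\sum_{i\in R}(A_{il}-D_{il})(e_i-\kappa e_l)\qquad(l\in I).
\]
Call $D$ \emph{useful} for $A$ if there is $\lambda\in\Z^I$, with $|\lambda|_\infty\le Z^2$ and some coordinate equal to $1$, such that $y=\sum_l\lambda_ly_l$ satisfies
\begin{equation}\label{eqn:useful}
\gcd(\ell,\ell M^{-1}y)\le\gamma_0,\qquad |M^{-1}y|\ge\|M^{-1}\|/\gamma_0 .
\end{equation}
The graph $A$ is \textbf{$R$-generic} if, for every $I$, the proportion of $D$ which are not useful is at most $2^{-rs/2}$.
\end{definition}

\begin{lemma}\label{lemma:generic}
If $A$ is good and $M$ is non-singular, then $A$ is $R$-generic for at least half of all sets $R$ of size $w$.
\end{lemma}

Let $M_t$ be the leading principal submatrix of order $t\ge1$. We call $A$ \textbf{ordered} if $M$ is non-singular and no two consecutive matrices among $M_{n_0},\dots,M_n$ are singular.

For the last two lemmas, fix $x\ne0$, a set $R$ of size $w$, and a set $\CE$ of good, $R$-generic, ordered graphs, all having $\det M=x$. Suppose that
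\[
|\CE|=2^{\binom n2-\delta},\qquad \delta\le 3nb .
\]
Let $K(u\mid v)$ denote the plain Kolmogorov complexity of $u$ given $v$, that is, the length of a shortest program which computes $u$ from $v$. The data $n,Z,M_0,\kappa,x,R,\CE$ and the parameters above are always part of the condition. We use the following standard facts \cite[Chapter 2]{LV}.
\begin{itemize}
\item Fewer than $2^{k+1}$ objects $u$ have $K(u\mid v)\le k$. So every non-empty finite set $\Omega$ has an element with $K(u\mid v)\ge\log|\Omega|-1$.
\item If $u$ lies in a finite set $\Omega$ which can be enumerated given $v$, then $K(u\mid v)\le\log|\Omega|+O(1)$.
\item (Chain rule.) If $u$ and $u'$ have length $n^{O(1)}$, then, uniformly in $v$,
\[
K(u,u'\mid v)=K(u\mid v)+K(u'\mid u,v)+O(\log n).
\]
\end{itemize}
Integer parameters of size $n^{O(1)}$ will be supplied to a program without comment, at a cost of $O(\log n)$ bits each. Fix $A\in\CE$ with
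\begin{equation}\label{eqn:incompressible}
K(A)\ge\tbinom n2-\delta-1,
\end{equation}
and write $h=h(M)$ for this graph.

\begin{lemma}\label{lemma:growth}
The principal block of $M^{-1}$ on the last $a$ indices has complexity at least $ah-\tO(a^2)$.
\end{lemma}

\begin{lemma}\label{lemma:compress}
We have $\delta\ge h-O(nb/\log n)$.
\end{lemma}

The four lemmas are proved in Sections \ref{sec:regular}--\ref{sec:compress}. We first deduce the theorems from them.

\begin{proof}[Proof of Theorem \ref{thm:general}]
By Lemma \ref{lemma:regular}, the graphs which are not good contribute at most $1$ to the expectation. For an integer $0\le h_0\le3nb$, let $\CE_0$ be the set of good graphs with $\det M=x$ and $h_0\le h(M)<h_0+1$. It is enough to prove that
\begin{equation}\label{eqn:level}
\P(A\in\CE_0)\le2^{-h_0+O(nb/\log n)} .
\end{equation}
Assume that $\CE_0$ is non-empty. By Lemma \ref{lemma:generic} and averaging, there is a set $R$ such that at least half of the graphs in $\CE_0$ are $R$-generic.

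The inverse of a non-singular symmetric matrix of order $t$ has a non-zero principal minor of order $1$ or $2$. By Jacobi's identity, the matrix itself then has a non-zero principal minor of order $t-1$ or $t-2$. So each graph in $\CE_0$ becomes ordered after a suitable relabelling of the vertices, which we apply to $M_0$ and $R$ as well. Only the list of the last $n-n_0$ vertices matters here. By the pigeonhole principle, a single relabelling produces a set $\CE$ as above with $|\CE|\ge\frac12n^{-9ab}|\CE_0|$.

For this set, either $\delta>3nb\ge h_0$, or Lemma \ref{lemma:compress} gives $\delta\ge h_0-O(nb/\log n)$. In both cases \eqref{eqn:level} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $Z=n$ and $\kappa=0$. By (G1) and Stirling's formula, $\dtr M\ge(c\sqrt n)^n$ for every good graph. The claim for $M_0+A$ follows from Theorem \ref{thm:general} and Lemma \ref{lemma:regular}.

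Now conjugate $\Xi_{n+1}$ by a diagonal sign matrix so that every entry of the first row equals the corner entry $\xi$. The Schur complement of that entry is $-2\xi(D_0+A)$, where $D_0$ is a diagonal zero-one matrix and $\xi,D_0,A$ are independent. Condition on $\xi$ and $D_0$, and apply the case just proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:trees}]
In $G(n+1,1/2)$, condition on the edges at the last vertex. By Kirchhoff's theorem the number of spanning trees is $(-1)^n\det M$, where $\kappa=1$ and $-M_0$ is a diagonal zero-one matrix.

Apply Chernoff's bound to the edges leaving a set of $\lceil C\log n\rceil$ vertices, and take a union bound over such sets. With probability at least $1-n^{-n}$, only $O(\log n)$ vertices have degree less than $n/4$. Also, $A$ has Frobenius norm at most $n$, so at most $64$ of its singular values exceed $n/8$. On this event, all but $O(\log n)$ singular values of $M$ are at least $n/8$, and hence $\dtr M\ge(cn)^n$. Apply Theorem \ref{thm:general} with $Z=n$.
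\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spectra}]
Take $Z=\lfloor2^{n^{c_0}}\rfloor$ and let $M_0$ be $Z$ times the identity. Use $\kappa=0$ for the adjacency matrix and $\kappa=1$ for the Laplacian. All singular values of $M$ are at least $Z/2$, and $f$ determines the non-zero number $\det M$. The probability in question is therefore at most $Z^{Cn/\log n}(2/Z)^n$.
\end{proof}

\section{The Proof of Lemma \ref{lemma:regular}}\label{sec:regular}

We replace the degree vector $A\mathbf 1$ by an arbitrary fixed vector in $\{0,\dots,n-1\}^n$, and include the $n^n$ choices in each union bound below. Thus the diagonal of $M$ is deterministic in this section.

\medskip\noindent\textbf{Proof of (G1).}
We use the following case of the restricted invertibility theorem of Spielman and Srivastava \cite{SS}: if $U$ is a $t\times i$ matrix with orthonormal columns, then some $\lfloor i/4\rfloor$ of its rows form a matrix $U_T$ whose singular values are all at least $\frac12\sqrt{i/t}$.

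Let $N$ be a principal submatrix, let $i\ge n^{2/3}$, and put $\eta=c_1i^{3/2}/n$. Suppose that $N$ has $i$ singular values below $\eta$. Let $U$ consist of the corresponding singular vectors, and let $V$ be $U$ times the pseudoinverse of $U_T$. Then the rows of $V$ in $T$ form the identity, and
\[
\|V\|\le2\sqrt{n/i},\qquad \|NV\|\le2\eta\sqrt{n/i}.
\]
Fix $T$, and condition on all entries outside $T\times T$. If two outcomes $N,N'$ admit such matrices $V,V'$, then the $T\times T$ block of $N-N'$ equals $V'^{\mathsf T}(N-N')V$. Its norm is at most $8\eta n/i=8c_1\sqrt i$. For small $c_1$, the two outcomes therefore differ in at most $|T|^2/100$ entries. So all such outcomes lie in one small Hamming ball, which has probability $\exp(-cn^{4/3})$.

Next, suppose that $N$ has corank $i>g$ modulo a prime $p$. A symmetric matrix over a field has a non-singular principal submatrix whose order equals the rank. The complementary $i\times i$ block is then determined modulo $p$ by the other entries. For a given position of the block, this has probability at most $2^{-\binom i2}$. It suffices to treat $p\le Z^{3n}$: for larger $p$, the corank equals the corank over $\Q$, which is at most the corank modulo $2$.

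Both union bounds have $Z^{O(n)}$ terms. Hence (G1) fails with probability at most $\exp(-cn^{4/3})$.

\medskip
Before proving (G2), we introduce some terminology. Call a family in $\R$ or $\R/\Z$ \emph{$\eta$-dissociated} if every non-trivial combination of it with coefficients $0,\pm1$ is at distance more than $\eta$ from zero. Two facts are immediate.
\begin{itemize}
\item[(D1)] If a family has an $\eta$-dissociated subfamily of size $v$, then the sum of a uniformly random subfamily is within $\eta/2$ of a given point with probability at most $2^{-v}$.
\item[(D2)] Every member of a family is within $\eta$ of a combination, with coefficients $0,\pm1$, of any maximal $\eta$-dissociated subfamily.
\end{itemize}
We write $\|\theta\|_*$ for the distance from $\theta$ to the nearest integer vector in the sup norm.

\medskip\noindent\textbf{Proof of (G2).}
Fix $P,Q,m$ and the appended columns. Let $e=|Q\setminus P|$, and let $p=|P|+m$ be the number of columns of $B$; we may assume $p\le n$. For a large constant $C$, put
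\[
v=\lceil C(m+1)nb/e\rceil,\qquad \Gamma=Z^{6(v+m)+9},\qquad\eta=\Gamma^{-3}.
\]
If (G1) holds and $B$ has independent columns, then $B$ has a non-singular $p\times p$ submatrix $B_0$ which uses at most $g+m\le e/2$ rows from $Q\setminus P$. Fix the position of $B_0$ and condition on its entries. At least $e/2$ rows of $Q\setminus P$ remain, and their entries in the columns $P$ are still independent.

Consider the vectors $\theta'\in\eta\Z^p\cap[0,1)^p$ with $\|B_0\theta'\|_*\le Z^6\eta$. Each coordinate of $B_0\theta'$ lies in $\eta\Z$ and has absolute value at most $Z^5$, so it has at most $Z^{12}$ possible values. Hence there are at most $Z^{12n}$ such vectors. If the coordinates of $\theta'$ in $P$ include $v$ which are $2Z^6\eta$-dissociated in $\R/\Z$, then (D1) gives
\[
\P(\|B\theta'\|_*\le Z^6\eta)\le2^{-ve/2}.
\]
For each $m$, the total number of choices made so far is $Z^{O((m+1)n)}$. If $C$ is large, then outside an event of probability $Z^{-5n}$, no such $\theta'$ satisfies $\|B\theta'\|_*\le Z^6\eta$ for any of these choices. We assume this from now on.

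We claim that
\begin{equation}\label{eqn:rational}
\|B\theta\|_*\le\eta\quad\Longrightarrow\quad\|q\theta\|_*\le\Gamma^{-2}\ \text{ for some integer }1\le q\le\Gamma .
\end{equation}
Reduce $\theta$ modulo $1$ and round it down to $\theta'\in\eta\Z^p$. Then $\|B\theta'\|_*\le Z^6\eta$. Let $T$ consist of the appended indices and the indices of a maximal $2Z^6\eta$-dissociated subfamily of $(\theta'_i)_{i\in P}$. Then $|T|\le v+m$. By (D2), there is a $p\times|T|$ matrix $Y$ with entries $0,\pm1$, whose rows in $T$ form the identity, such that
\[
\|\theta-Y\theta'_T\|_*\le3Z^6\eta .
\]
The integer matrix $BY$ has independent columns and entries of size at most $Z^5$, and $\|BY\theta'_T\|_*\le Z^{12}\eta$. Let $q\le Z^{6|T|}$ be the absolute value of a non-zero maximal minor of $BY$ (with $q=1$ if $T$ is empty). Cramer's rule gives $\|q\theta'_T\|_*\le Z^{6|T|+7}\eta$. Hence $\|q\theta\|_*\le\Gamma\eta$, which proves \eqref{eqn:rational}.

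Suppose that $B\theta$ is integral. By \eqref{eqn:rational}, $q\theta$ differs from an integer vector by some $\phi$ with $|\phi|_\infty\le\Gamma^{-2}$. Then $B\phi$ is integral and $|B\phi|_\infty<1$, so $\phi=0$. Thus every element of the finite abelian group $\{\theta\bmod1: B\theta\text{ integral}\}$ has order at most $\Gamma$, and so its exponent is at most $\Gamma$.

Finally, a vector with $|\theta|_\infty=1/(2\Gamma)$ violates the conclusion of \eqref{eqn:rational}, so it has $|B\theta|>\eta$. By scaling, $|B\theta|\ge\Gamma^{-3}|\theta|$ for all $\theta$. Therefore $B$ is $\Gamma^3$-injective, which gives (G2) for a suitable $C_1$. \qed

\section{The Proof of Lemma \ref{lemma:generic}}

Put $\gamma_1=2^{Crb^2}$, with $C$ so large that $\gamma_1$ exceeds the value of $\gamma$ in (G2) whenever $m\le r$ and $|Q\setminus P|\ge n/2$. Note that $\log\gamma_1=\tO(n^{0.1})$.

The number $\ell$ is the exponent of the group $M^{-1}\Z^n/\Z^n$. Fix an element $\theta^0$ of order $\ell$. We define \emph{test vectors} $\theta$ of two kinds, each with a tolerance $\eta$.
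\begin{itemize}
\item Let $f>\gamma_1$ be a divisor of $\ell$ with no proper divisor exceeding $\gamma_1$. We take $\theta=(\ell/f)\theta^0\in(\R/\Z)^n$, which has order $f$, and $\eta=0$.
\item If the least singular value of $M$ is at most $\gamma_1^{-2}$, we take a corresponding unit eigenvector $\theta\in\R^n$ and $\eta=\gamma_1^{-2}$.
\end{itemize}
Each $f$ is a product of at most $1+\log\gamma_1$ primes, and $\ell$ has at most $3nb$ prime factors. So there are $2^{O(rb^3)}$ test vectors.

Fix a test vector $\theta$ and a set $T$ of at most $r$ indices. Let $T^*\supset T$ be the set of $i$ such that $\theta_i$ is within $\eta$ of an integer combination of $(\theta_j)_{j\in T}$ with coefficients of size at most $n$. We claim that $|T^*|<n/2$.

Suppose not. Let $\bar\theta$ be the restriction of $\theta$ to $T\cup([n]\setminus T^*)$. Then $\theta$ is within $\eta$ of $Y\bar\theta$ in every coordinate, for an integer matrix $Y$ with independent columns and entries of size at most $n$. The matrix $MY$ consists of the columns of $M$ outside $T^*$ and $|T|$ further columns. By (G2), it is $\gamma_1$-injective. For a test vector of the first kind, $MY\bar\theta$ is integral. So $\bar\theta$, and hence $\theta$, has order at most $\gamma_1$, a contradiction. For the second kind, we have $|\bar\theta|\ge1/(2n^2)$ and $|MY\bar\theta|\le Z^4\gamma_1^{-2}$, which is again a contradiction. This proves the claim.

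It follows that a random $R$ lies in a given $T^*$ with probability at most $2^{-w}$. By the union bound, at least half of all $R$ lie in no $T^*$ for any test vector. Fix such an $R$, and a set $I$ as in Definition \ref{def:generic}.

For each test vector and each $l\in I$, the family $(\theta_i-\kappa\theta_l)_{i\in R}$ has an $\eta$-dissociated subfamily of size $r$. Otherwise (D2) would give $R\subset T^*$, where $T$ consists of $l$ and the indices of a maximal such subfamily. For uniformly random $D$ the vectors $y_l$ are independent. By (D1), outside an event of probability
\[
2^{O(rb^3)}2^{-rs}+2^{-ws}\le2^{-rs/2},
\]
some $y_l$ is non-zero, and for every test vector some $\theta\cdot y_l$ is at distance more than $\eta/2$ from zero. We show that every such $D$ is useful.

Choose integers $f_l$ with $\theta^0\cdot y_l=f_l/\ell$ modulo $1$, and let $d$ be the greatest common divisor of $\ell$ and all the $f_l$. Then $d\le\gamma_1$, since otherwise a test vector of the first kind would annihilate every $y_l$. We also have
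\begin{equation}\label{eqn:maxnorm}
\max_l|M^{-1}y_l|\ge Z^{-3}\gamma_1^{-2}\|M^{-1}\| .
\end{equation}
If there is a test vector of the second kind, this follows from $|M^{-1}y_l|\ge\|M^{-1}\|\,|\theta\cdot y_l|$. If there is none, then $\|M^{-1}\|\le\gamma_1^2$, and any non-zero $y_l$ will do.

Set one coordinate of $\lambda$ equal to $1$, and choose the others independently and uniformly among the integers in $[-Z^2,Z^2]$. By projecting on the longest of the vectors $M^{-1}y_l$, we see that $|M^{-1}y|\ge\max_l|M^{-1}y_l|$ with probability at least $1/2$.

A prime power $p^j$ dividing $\ell/d$ divides $\sum_l\lambda_lf_l/d$ with probability at most $p^{-j}+Z^{-2}$. Indeed, either some random $\lambda_l$ has a coefficient prime to $p$, or the sum is never divisible by $p$. Mertens' estimate and $\log\ell\le3nb$ now give
\[
\E\log\gcd\Big(\frac\ell d,\sum_l\frac{\lambda_lf_l}d\Big)\le\sum_{p\mid\ell}\frac{\log p}{p-1}+\frac{\log\ell}{Z^2}=O(b).
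\]
By Markov's inequality, with probability at least $3/4$ the order of $\theta^0\cdot y$ is at least $\ell/(\gamma_1Z^{O(1)})$. This order is at most the order of $y$ in $\Z^n/M\Z^n$, which equals $\ell/\gcd(\ell,\ell M^{-1}y)$. Together with \eqref{eqn:maxnorm}, this shows that some $\lambda$ satisfies \eqref{eqn:useful}. \qed

\section{Blocks of the inverse}

This section contains the estimates shared by the proofs of Lemmas \ref{lemma:growth} and \ref{lemma:compress}. Let $N$ be a non-singular principal submatrix of $M$ of order $t$, and let $J$ be a set of $j$ of its indices. Let $G$ be the $J\times J$ block of $N^{-1}$, let $B_J$ be $N$ with the columns in $J$ removed, and put
\[
\pi z=(N^{-1}z)_J .
\]
Let $\vol B_J=\det(B_J^{\mathsf T}B_J)^{1/2}$, and let $\tau(B_J)$ be the greatest common divisor of the maximal minors of $B_J$. By the Smith normal form, $\tau(B_J)$ is the index of the row lattice of $B_J$ in $\Z^{t-j}$. It is also the index of the column lattice in the set of all integer points of the column space.

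For an integer $\rho\ge Z$, we say that $z\in\Z^t$ has \emph{cost} at most $\rho$ (with respect to $J$) if both of the following hold:
\begin{itemize}
\item $qz=N\alpha+\beta$ for some integer $1\le q\le\rho$ and some $\alpha\in\Z^t$, $\beta\in\Z^J$;
\item $z=N\alpha+\beta$ for some $\alpha\in\R^t$, $\beta\in\R^J$ with $|\alpha|,|\beta|\le\rho$.
\end{itemize}

\begin{lemma}\label{lemma:cost}
If $z$ and $z'$ have cost at most $\rho$, then
\[
K(\pi z\mid G)\le h(N)+O((j+1)\log\rho),\qquad K(z^{\mathsf T}N^{-1}z'\mid G,\pi z,\pi z')=O(\log\rho).
\]
\end{lemma}

\begin{proof}
Consider the lattice $\Lambda=\Z^J+G\Z^J$ and the ellipsoid $\mathcal B=\{\alpha+G\beta:|\alpha|^2+|\beta|^2\le1\}$ in $\R^J$. Then $q\pi z$ lies in $\Lambda\cap2\rho^2\mathcal B$.

Since $\Lambda\subset\pi(\Z^t)$ and $\Z^J=\pi(N\Z^t)$, the covolume of $\Lambda$ is at least $1/|\det N|$. The singular values of $G$ are dominated by those of $N^{-1}$, so the volume of $\mathcal B$ is at most $C^j\dtr(N^{-1})=C^j2^{h(N)}/|\det N|$. Finally, $\Lambda$ is generated by $2j$ vectors of $\mathcal B$, so it has a fundamental domain inside $j\mathcal B$. Comparing volumes gives
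\[
|\Lambda\cap2\rho^2\mathcal B|\le C^j(2\rho^2+j)^j2^{h(N)},
\]
which proves the first bound.

For the second, write $qz=N\alpha+\beta$ and $q'z'=N\alpha'+\beta'$. For any $\bar\alpha,\bar\beta\in\R^J$ with $q\pi z=\bar\alpha+G\bar\beta$, the symmetry of $G$ gives
\[
q\,z^{\mathsf T}N^{-1}z'-\bar\beta\cdot\pi z'=\alpha\cdot z'+\frac1{q'}\big((\beta-\bar\beta)\cdot\alpha'_J+(\bar\alpha-\alpha_J)\cdot\beta'\big).
\]
Given $G,\pi z$ and $q$, a program can find an integral pair $\bar\alpha,\bar\beta$. With the integral representations of $z$ and $z'$, the identity then determines $z^{\mathsf T}N^{-1}z'$ modulo $(qq')^{-1}\Z$. For $q=q'=1$, a program can also find a rational pair $\bar\alpha,\bar\beta$ with norms at most $2\rho$. With the real representations, the identity then determines the same number up to an additive error $\rho^{O(1)}$. Only $\rho^{O(1)}$ possibilities remain.
\end{proof}

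\begin{lemma}\label{lemma:blocks}
Suppose that $A$ is good, $t\ge n_0$ and $w\le j\le2a$. Then:
\begin{itemize}
\item[(a)] $B_J$ is $2^{\tO(n/j)}$-injective, and every $z\in\Z^t$ with $|z|_\infty\le2Z$ has cost at most $2^{\tO(n/j)}$;
\item[(b)] $\log(\vol B_J/\tau(B_J))=h(M)+\tO(a)$;
\item[(c)] if $z$ is uniform on $\{0,\dots,2^{4b}-1\}^t$, then $\pi z$ takes each value with probability at most $2^{-h(M)+\tO(a)}$.
\end{itemize}
\end{lemma}

\begin{proof}
By (G2), $B_J$ is $\gamma$-injective with $\log\gamma=\tO(n/j)$. By duality, the row lattice of $B_J$ contains $q\Z^{t-j}$ for some $q\le\gamma$, and $B_J^{\mathsf T}$ has a right inverse of norm at most $\gamma$. The coordinates of $N\alpha$ outside $J$ are given by $B_J^{\mathsf T}\alpha$, so (a) follows.

Let $N'$ be the principal submatrix of $N$ on the indices outside $J$. The singular values of $B_J$ dominate those of $N'$, are dominated by those of $M$, and are at least $1/\gamma$. So (G1) gives
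\[
\gamma^{-g}2^{h(N')}\le\vol B_J\le2^{h(M)} .
\]
The quotient of $\Z^{t-j}$ by the row lattice of $B_J$ has exponent at most $\gamma$. By the corank bound for $N'$ in (G1), it is generated by $g$ elements. Hence $\tau(B_J)\le\gamma^g$. As $g\log\gamma=\tO(n^{2/3+0.2})$, part (b) follows from \eqref{eqn:interlace}.

By the Cauchy--Binet formula, $B_J$ has a maximal square submatrix $B_0$ with $|\det B_0|\ge n^{-j}\vol B_J$. The kernel of $\pi$ is the column space of $B_J$. So each fibre of $\pi$ in $\Z^t$ is a union of $\tau(B_J)$ cosets of the column lattice. Restricting to the rows of $B_0$ turns each of these into a coset of $B_0\Z^{t-j}$. By comparing volumes, such a coset has at most $(2^{4b}+4nZ)^{t-j}/|\det B_0|$ points in $\{0,\dots,2^{4b}-1\}^{t-j}$. Since $2^{4b}\ge Z^4$, each fibre has probability $O(\tau(B_J)/|\det B_0|)$. Now (c) follows from (b).
\end{proof}

\section{The Proof of Lemma \ref{lemma:growth}}

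For $t\ge n_0$ such that $M_t$ is non-singular, let $G(t,j)$ be the principal block of $M_t^{-1}$ on its last $j$ indices, and put $\Phi(t,j)=K(G(t,j))$. By Lemmas \ref{lemma:cost} and \ref{lemma:blocks}(a), there is a number $L=\tO(n)$ with $L\ge3nb$ such that, for $w\le j\le2a$ and all integer vectors $z$ with $|z|_\infty\le2Z$,
\begin{equation}\label{eqn:lipschitz}
K(\pi z\mid G(t,j))\le L,\qquad |\Phi(t,j+1)-\Phi(t,j)|\le L .
\end{equation}

We begin by analysing the addition of a few vertices. Fix such a $t$, an integer $w\le j\le a$, and $\mu\in\{8b,8b+1\}$ with $t+\mu\le n$. Write $G=G(t,j)$ and $k=\lceil\sqrt n\rceil$. Let $T$ consist of the $k$ indices immediately preceding the block. Put $v_l=\pi e_l$ and $V=(v_l)_{l\in T}$.

Let $X^0$ and $X^*$ be the submatrices of $M_0$ and $A$, respectively, with rows $1,\dots,t$ and columns $t+1,\dots,t+\mu$. For $X\in\{0,1\}^{t\times\mu}$, let $\Pi(X)$ be the result of applying $\pi$ to each column of $X^0+X$. Finally, set
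\[
\delta^*=\max\{0,\,t\mu-K(X^*\mid M_t)\}.
\]

\begin{lemma}\label{lemma:switch}
We have
\[
K(\Pi(X^*)\mid G)\ge h+\frac{\mu-1}kK(V\mid G)-\tO(a+\delta^*\sqrt n).
\]
\end{lemma}

\begin{proof}
Put $\eps=b^4L(k^{-1/2}+\delta^*/k)=\tO(n^{3/4}+\delta^*\sqrt n)$. The first two terms on the right hand side are $\tO(L)$, so we may assume $\eps\le L$.

Let $\Omega$ be the set of all $X$ with $K(\Pi(X)\mid G)\le K(\Pi(X^*)\mid G)$. It contains $X^*$, and it can be enumerated from $M_t$ and $O(\log n)$ further bits. Its density in $\{0,1\}^{t\times\mu}$ is therefore at least $2^{-\delta^*-O(\log n)}$.

For $l\in T$, let $\omega_l=K(v_l\mid G,v_{<l})$, where $v_{<l}$ lists the earlier members of $V$. Let $\omega$ be the average of the $\omega_l$. The chain rule gives $\omega=K(V\mid G)/k+O(\log n)$. Since $0\le\omega_l\le2L$, at least $k\eps/(2L)$ indices satisfy $\omega_l\ge\omega-\eps$. Divide these indices into classes $T_2,\dots,T_\mu$, each of size at least $b^3(\sqrt k+\delta^*)/20$.

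Let $p\in\Z^\mu$ list each of $1,2,4,\dots,2^{4b-1}$ twice, in non-decreasing order, with an extra $1$ if $\mu$ is odd. For $2\le i\le\mu$, define $f_i\in\Z^\mu$ by
\[
f_i=\begin{cases}e_{i-1}-e_i&\text{if }p_i=p_{i-1},\\ e_{i-2}+e_{i-1}-e_i&\text{if }p_i=2p_{i-1}.\end{cases}
\]
These $\mu-1$ vectors are linearly independent and orthogonal to $p$.

Call a row $l\in T_i$ of $X$ \emph{switchable} if adding either $f_i$ or $-f_i$ to it produces a zero-one vector. At most one of the signs works. The resulting \emph{switch} is an involution which preserves $Xp$. For uniformly random $X$, the rows are switchable independently, each with probability at least $1/4$.

We claim that some $X\in\Omega$ has the following two properties.
\begin{itemize}
\item[(i)] $K(\Pi(X)p\mid G)\ge h-\delta^*-\tO(a)$.
\item[(ii)] For every $F\subset T$ with $|F|\le\sqrt k$, some $X'\in\Omega$ can be obtained from $X$ by switching a set of rows which avoids $F$ and meets every class $T_i$.
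\end{itemize}
To prove the claim, take $X$ uniformly from the whole cube. Select one column for each power of two in $p$, and condition on the other columns. Then $Xp$ is uniform on a translate of the box in Lemma \ref{lemma:blocks}(c). Few objects have low complexity, so with a suitable error term (i) fails with probability less than a quarter of the density of $\Omega$.

For (ii), fix $F$ and partition the cube into orbits under the switches outside $F$. Consider an orbit which has $n_i$ switchable rows in $T_i\setminus F$. Suppose that it contains some $X\in\Omega$ for which no suitable $X'$ exists. Then every element of $\Omega$ in this orbit agrees with $X$ on some class, so $\Omega$ occupies a proportion at most $\sum_i2^{-n_i}$ of the orbit. Averaging over the orbits and summing over $F$, we find that the elements of $\Omega$ violating (ii) have density at most
\[
(n+1)^{\sqrt k}\sum_{i=2}^\mu(7/8)^{|T_i|-\sqrt k}
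\]
in the cube. This is also less than a quarter of the density of $\Omega$, and the claim follows.

Fix such an $X$, and put $\omega'_l=K(v_l\mid G,\Pi(X),v_{<l})$. Then $\omega'_l\le\omega_l+O(1)$. By the chain rule and \eqref{eqn:lipschitz},
\[
\sum_{l\in T}(\omega_l-\omega'_l)\le K(\Pi(X)\mid G)+O(k\log n)=O(\mu L).
\]
So the set $F=\{l:\omega'_l<\omega_l-\eps\}$ has size $O(\mu L/\eps)$, which is at most $\sqrt k$. Take $X'$ from (ii). We have $X'-X=\sum_id_if_i^{\mathsf T}$, where each $d_i$ is a non-zero vector with entries $0,\pm1$ supported on $T_i\setminus F$. Since the $f_i$ are independent, $\Pi(X)$ and $\Pi(X')$ determine all the vectors $\pi d_i$.

Let $l_i$ be the largest index in the support of $d_i$, and reveal the $\pi d_i$ in increasing order of $l_i$. The $d_i$ themselves can be described in $O(k\log n)$ bits. Given this description and $v_{<l_i}$, we can compute the vectors revealed before $\pi d_i$, and we can compute $v_{l_i}$ from $\pi d_i$. The chain rule therefore gives
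\begin{equation}\label{eqn:lowerswitch}
K(\Pi(X')\mid G,\Pi(X))\ge\sum_{i=2}^\mu\omega'_{l_i}-\tO(k)\ge(\mu-1)(\omega-2\eps)-\tO(k).
\end{equation}
On the other hand, $\Pi(X)p=\Pi(X')p$ can be computed from either matrix. Hence
\[
K(\Pi(X')\mid G,\Pi(X))\le K(\Pi(X')\mid G)-K(\Pi(X)p\mid G)+O(\log n).
\]
Combining this with \eqref{eqn:lowerswitch}, property (i) and the fact that $X'\in\Omega$ proves the lemma.
\end{proof}

Now suppose that $M_{t+\mu}$ is also non-singular. Put $Y=X^0+X^*$, and let $\Sigma$ be the Schur complement of $M_t$ in $M_{t+\mu}$. Then
\[
M_{t+\mu}^{-1}=\begin{pmatrix}M_t^{-1}+M_t^{-1}Y\Sigma^{-1}Y^{\mathsf T}M_t^{-1}&-M_t^{-1}Y\Sigma^{-1}\\-\Sigma^{-1}Y^{\mathsf T}M_t^{-1}&\Sigma^{-1}\end{pmatrix}.
\]
Thus $G(t+\mu,j+\mu)$ determines $\Sigma$, then $\Pi(X^*)$, and then $G$.

The block $G(t,j+k)$ consists of $G$, $V$ and $k^2$ further entries. By Lemmas \ref{lemma:cost} and \ref{lemma:blocks}(a), each of these entries has complexity $\tO(n/w)$ given $G$ and $V$. As $kn/w\le a$, Lemma \ref{lemma:switch} yields
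\begin{equation}\label{eqn:step}
\Phi(t+\mu,j+\mu)\ge\Phi(t,j)+\frac{\mu-1}k\big(\Phi(t,j+k)-\Phi(t,j)\big)+h-\tO(a+\delta^*\sqrt n).
\end{equation}

We smooth $\Phi$ by setting $\Psi(t,j)=\frac1w\sum_{i=0}^{w-1}\Phi(t,j+i)$. By \eqref{eqn:lipschitz}, the second differences of $\Psi$ in $j$ are $O(L/w)$. Therefore
\[
\Psi(t,j)+\frac{\mu-1}k\big(\Psi(t,j+k)-\Psi(t,j)\big)=\Psi(t,j+\mu-1)+O(\mu kL/w),
\]
and the error term is $\tO(n^{0.7})$. Averaging \eqref{eqn:step} and shifting $j$, we obtain
\begin{equation}\label{eqn:gain}
\Psi(t+\mu,j+1)\ge\Psi(t,j)+h-\tO(a+\delta^*\sqrt n)\qquad(2w\le j\le a-w).
\end{equation}

Since $A$ is ordered, we can work backwards from $n$ to choose indices
\[
n_0\le t_0<t_1<\dots<t_{a-3w}=n,
\]
with all gaps in $\{8b,8b+1\}$ and all $M_{t_i}$ non-singular. Let $\delta^*_i$ be the value of $\delta^*$ for the step from $t_i$ to $t_{i+1}$. We can describe $A$ as follows: give its degree vector and its restriction to the first $t_0$ vertices, and then at each step give a shortest description of $X^*$ from $M_{t_i}$ together with the edges among the new vertices. This description has length at most $\binom n2-\sum_i\delta^*_i+O(n\log n)$. By \eqref{eqn:incompressible}, $\sum_i\delta^*_i=O(nb)$.

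Summing \eqref{eqn:gain} over the pairs $(t,j)=(t_i,2w+i)$ now gives
\[
\Psi(n,a-w)\ge(a-3w)h-\tO(a^2+n^{3/2})=ah-\tO(a^2).
\]
Every block appearing in $\Psi(n,a-w)$ is a submatrix of $G(n,a)$, so Lemma \ref{lemma:growth} follows. \qed

\section{The Proof of Lemma \ref{lemma:compress}}\label{sec:compress}

We first prove a deterministic counting statement. In the application, $H$ will be a block of $(M+E)^{-1}$, and $(1-HE)^{-1}H$ will be the corresponding block of $M^{-1}$. Here $1$ denotes the identity matrix.

\begin{lemma}\label{lemma:count}
Let $W$ be an index set of size at most $2a$. Fix a symmetric integer $W\times W$ matrix $E$, a non-zero $\lambda\in\Z^W$, a rational bilinear form on $\lambda^\perp$, and integers $\ell\ge1$ and $\gamma\ge\rho\ge n$. Put $y=E\lambda$. Call a symmetric matrix $H$ \emph{admissible} if, with $u=Hy-\lambda$, the following hold.
\begin{itemize}
\item[(i)] $1-HE$ is invertible, and $(1-HE)^{-1}H$ restricts to the given form on $\lambda^\perp$.
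\item[(ii)] $\ell H$ is integral, $u\neq0$, $\gcd(\ell u)\le\gamma$, $\|H\|\le\gamma|u|$, and $|\ell u\cdot y|\le Z^{4n}$.
\item[(iii)] $H$ has at most $g$ eigenvalues outside $[-1,1]$, and $(\Z^W+H\Z^W)/\Z^W$ is generated by $g$ elements.
\item[(iv)] There is $p\in\Z^W$ with $Hp\in\Z^W$ and $u\cdot p\in\{1,\dots,\rho\}$. There is also $p'\in\R^W$ with $u\cdot p'=1$ and $|p'|,|Hp'|\le\rho$.
\end{itemize}
Then the number of admissible matrices is at most $2^{O(nb/\log n)}\gamma^{O(g)}\rho^{O(a)}$.
\end{lemma}

\begin{proof}
Let $H$ and $\bar H$ be admissible, and put a bar on the objects belonging to $\bar H$. We have
\[
\bar H-H=(1-\bar HE)\big[(1-\bar HE)^{-1}\bar H-(1-HE)^{-1}H\big](1-EH).
\]
The matrix $1-EH$ maps $u^\perp$ into $\lambda^\perp$, and similarly for $\bar H$. So (i) and the definition of $u$ give
\begin{equation}\label{eqn:vanish}
\bar v^{\mathsf T}(\bar H-H)v=0\quad\text{for }v\perp u,\ \bar v\perp\bar u,\qquad\qquad(\bar H-H)y=\bar u-u .
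\end{equation}
Write $\ell u=d\xi$, where $\xi$ is a primitive integer vector and $1\le d\le\gamma$.

Our first aim is to divide the admissible matrices into $2^{O(nb/\log n)}\gamma^{O(1)}$ classes, with $d$ constant on each class, so that any two matrices in the same class satisfy
\begin{equation}\label{eqn:z}
\bar H-H=uz^{\mathsf T}+z\bar u^{\mathsf T},\qquad\bar u=u+(u\cdot y)z,\qquad 2dz\in\Z^W
\end{equation}
for some vector $z$. We treat separately the matrices with $u\cdot y\neq0$ and those with $u\cdot y=0$.

Suppose that $u\cdot y\ne0$. The symmetric matrix $H-uu^{\mathsf T}/(u\cdot y)$ agrees with $H$ on $u^\perp$ and maps $y$ to $\lambda$. By \eqref{eqn:vanish}, it is the same for all admissible $H$ of this type. Multiplying by $\ell$, we see that $d\xi\xi^{\mathsf T}/(\xi\cdot y)$ is determined modulo integer matrices. In particular its denominator
\[
m=|\xi\cdot y|/\gcd(d,\xi\cdot y)\le Z^{4n}
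\]
is determined. There are then at most $2\gamma^2$ possibilities for the pair $(d,\xi\cdot y)$. Fix this pair. We have $\xi\xi^{\mathsf T}\equiv\bar\xi\bar\xi^{\mathsf T}\pmod m$. Since both vectors are primitive, $\bar\xi\equiv\zeta\xi\pmod m$ for some $\zeta$ with $\zeta^2\equiv1\pmod m$.

The number of such $\zeta$ is at most twice the number of divisors of $m$. We use the classical fact that a positive integer not exceeding $X$ has at most $2^{O(\log X/\log\log X)}$ divisors \cite[Theorem 317]{HW}. It shows that $\xi\bmod m$ has $2^{O(nb/\log n)}$ possible values. Once this residue is fixed, \eqref{eqn:z} holds with $z=(\bar\xi-\xi)/(\xi\cdot y)$.

Suppose instead that $u\cdot y=0$. Taking $v=y$ in \eqref{eqn:vanish} shows that all the vectors $u$ of this type are parallel. So $\ell u$ has at most $2\gamma$ possible values. Fix one of them. Then the form $\bar H-H$ vanishes on $u^\perp$, and hence $\ell(\bar H-H)=d(\xi z^{\mathsf T}+z\xi^{\mathsf T})$ for some $z$. Choose an integer vector $f$ with $f\cdot\xi=1$. Multiplying by $f$ on one side and on both sides, we find that $dz+d(z\cdot f)\xi$ and $2d(z\cdot f)$ are integral. Thus $2dz$ is integral, and \eqref{eqn:z} holds again.

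We refine the classes by fixing the integer $q=u\cdot p$ in (iv), and the position and sign of a largest coordinate of $u$. It remains to bound the size of a class. Fix $H$ in the class. By \eqref{eqn:z}, each $\bar H$ in the class is determined by its vector $z$. We derive three restrictions on $z$.

First, by symmetry, $\bar H-H=\frac12\big(z(u+\bar u)^{\mathsf T}+(u+\bar u)z^{\mathsf T}\big)$. This matrix has norm at least $\frac12|z||u+\bar u|$. Our refinement ensures that $|u+\bar u|\ge(|u|+|\bar u|)/\sqrt n$. So (ii) gives $|z|\le2\gamma\sqrt n$.

Second, applying \eqref{eqn:z} to $\bar p'$ gives
\[
z=\bar H\bar p'-H\bar p'-(z\cdot\bar p')u .
\]
Hence $z$ is within $2\rho$ of the subspace spanned by $u$ and the eigenvectors of $H$ with eigenvalues outside $[-1,1]$. This subspace has dimension at most $g+1$.

Third, applying \eqref{eqn:z} to $\bar p$ shows that $qz\in\Z^W+H\Z^W+\Q u$. By (iii), every finitely generated subgroup of the quotient of this group by $\Z^W$ is generated by $g+1$ elements. Since $2dqz$ is integral, $qz$ lies in one of at most $(2d)^{g+1}$ cosets of $\Z^W$.

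By the first two restrictions, the possible vectors $qz$ are covered by $\gamma^{O(g)}$ balls of radius $3\rho^2$. Each ball contains $\rho^{O(a)}$ points of each coset. So a class has at most $\gamma^{O(g)}\rho^{O(a)}$ elements.
\end{proof}

We return to the graph $A$ in \eqref{eqn:incompressible}. From now on $N=M$, and $G_J$ denotes the $J\times J$ block of $M^{-1}$.

\medskip\noindent\textbf{A bound on costs.}
For $J\subset[n]$, put
\[
\varphi(J)=\log\tau(B_J)+\log\big(Z^{3(n-|J|)}/\vol B_J\big).
\]
Then $0\le\varphi(J)\le3nb$. Let $I$ be disjoint from $J$. Modulo the row lattice of $B_J$, the vectors $e_l$ with $l\in I$ generate a group of order $\tau(B_J)/\tau(B_{J\cup I})$.

Next, project the columns of $M$ in $I$ onto the orthogonal complement of the column space of $B_{J\cup I}$. The singular values of the resulting matrix are at most $Z^3$, and their product is $\vol B_J/\vol B_{J\cup I}$. So the reciprocal of the smallest one is at most $Z^{3|I|}\vol B_{J\cup I}/\vol B_J$.

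These observations show that both terms of $\varphi$ are non-increasing in $J$. Choosing the real vector $\alpha$ in the span of the projected columns, they also show that every $z\in\Z^I$ with $|z|_\infty\le Z^2$ has cost at most
\begin{equation}\label{eqn:costphi}
2^{\varphi(J)-\varphi(J\cup I)+O(b)}
\end{equation}
with respect to $J$. Adding the vertices of $R$ one at a time and using Lemma \ref{lemma:cost}, we deduce that
\begin{equation}\label{eqn:GR}
K(G_R)=\tO(wn)=\tO(a^2).
\end{equation}

\medskip\noindent\textbf{Choosing a set of columns.}
Divide the last $a$ vertices of $[n]\setminus R$ into consecutive sets $I_1,\dots,I_{a/s}$ of size $s$. Put $J_0=R$ and $J_i=J_{i-1}\cup I_i$. We use the following notation.
\begin{itemize}
\item $D_i$ is the $R\times I_i$ submatrix of $A$, and $D=(D_1,\dots,D_{a/s})$.
\item $O_i$ lists the edge indicators of $A$ other than those in $D_1,\dots,D_i$.
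\item $\varphi_i=\varphi(J_{i-1})-\varphi(J_i)+b$.
\item $k_i=K(G_{J_i}\mid G_{J_{i-1}},D)$ and $\delta_i=ws-K(D_i\mid O_i)$.
\end{itemize}
By Lemma \ref{lemma:blocks}(b), $\sum_i\varphi_i=\tO(a)$. By Lemma \ref{lemma:cost} and \eqref{eqn:costphi}, $k_i\le sh+Csa\varphi_i$.

The set $J_{a/s}$ contains the last $a$ vertices of $[n]$, and $D$ consists of $wa$ bits. So Lemma \ref{lemma:growth}, \eqref{eqn:GR} and the chain rule give $\sum_ik_i\ge ah-\tO(a^2)$. Thus the non-negative numbers $sh+Csa\varphi_i-k_i$ have sum $\tO(a^2)$.

Finally, $\delta_i\ge-O(1)$. Since $O_{i-1}$ consists of $O_i$ and $D_i$, the chain rule and \eqref{eqn:incompressible} give $\sum_i\delta_i=O(nb)$.

Applying Markov's inequality to these three sums, we find an index $i$ with
\begin{equation}\label{eqn:choice}
\varphi_i=\tO(1),\qquad k_i\ge sh-\tO(a),\qquad\delta_i\le rs/4 .
\end{equation}
Write $I=I_i$, $J=J_{i-1}$ and $W=J_i$.

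\medskip\noindent\textbf{Choosing a second graph.}
Let $\Omega$ be the set of all $D'\in\{0,1\}^{R\times(W\setminus R)}$ which complete $O_i$ to a graph in $\CE$. It can be computed from $O_i$. We can describe $A$ by giving $O_i$ and an element of $\Omega$, so \eqref{eqn:incompressible} yields $\log|\Omega|\ge iws-\delta-O(\log n)$. Choose $D'\in\Omega$ with $K(D'\mid A)\ge\log|\Omega|-1$. Then
\[
K(D')-K(D'\mid A)\le\delta+O(\log n).
\]
The objects $G_W$, $G_J$ and $D$ can all be computed from $A$. Hence the chain rule gives
\begin{equation}\label{eqn:pay}
k_i\le K(G_W\mid G_J,D,D')+\delta+O(\log n).
\end{equation}

Let $A'\in\CE$ be the graph formed by $O_i$ and $D'$. Let $M'$ be its matrix, and let $\ell$ be the least common denominator of the entries of $M'^{-1}$. Since $\det M'=x$, the number $\ell$ divides $x$. Another use of the chain rule, together with \eqref{eqn:choice}, gives
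\[
K(D_i\mid A')\ge K(D_i\mid O_i)+K(D'\mid A)-K(D'\mid O_i)-O(\log n)\ge ws-rs/4-O(\log n).
\]
The matrices which are not useful for $A'$ can be listed given $A'$. There are at most $2^{ws-rs/2}$ of them, since $A'$ is $R$-generic. Therefore $D_i$ is useful for $A'$. Take $\lambda$ from Definition \ref{def:generic}, with $\lambda_{l_0}=1$.

The matrix $E=M'-M$ is supported on $W\times W$ and is determined by $D$ and $D'$. Its columns in $I$ are the vectors $y_l$ of Definition \ref{def:generic}. So $y=E\lambda$ satisfies \eqref{eqn:useful} with $M'$ in place of $M$.

\medskip\noindent\textbf{Checking admissibility.}
Let $H$ be the $W\times W$ block of $M'^{-1}$. We claim that $H$ is admissible for the restriction of $G_W$ to $\lambda^\perp$, with
\[
\log\rho=\tO(1),\qquad\log\gamma=\tO(n^{0.2}).
\]

The resolvent identity gives
\[
(1-HE)G_W=H,\qquad H(1+EG_W)=G_W .
\]
Also $\det(1-HE)=\det M/\det M'=1$. This proves (i).

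The singular values of $H$ are dominated by those of $M'^{-1}$, and $(\Z^W+H\Z^W)/\Z^W$ is a subquotient of $\Z^n/M'\Z^n$. So (iii) follows from (G1) for $A'$.

For (ii), put $u=Hy-\lambda$ and $\theta=M'^{-1}y-u$. The vector $\theta$ equals $\lambda$ on $W$. Hence it vanishes on $J$, it has $\theta_{l_0}=1$, and $E\theta=y$. It follows that
\[
B_J\theta=M\theta=M'\theta-y=-M'u .
\]
By Lemma \ref{lemma:blocks}(a), $B_J$ is $\gamma_2$-injective with $\log\gamma_2=\tO(n^{0.2})$. Thus $|\theta|\le\gamma_2Z^3|u|$, and in particular $u\ne0$. By \eqref{eqn:useful},
\[
\|H\|\le\|M'^{-1}\|\le\gamma_0|\theta+u|\le\gamma_0(1+\gamma_2Z^3)|u| .
\]
Let $d=\gcd(\ell u)$. Then $B_J(\ell\theta/d)$ is integral, so $d$ divides $q\ell\theta$ for some positive integer $q\le\gamma_2$. Consequently $d$ divides both $q\ell$ and $q\ell M'^{-1}y$, and \eqref{eqn:useful} gives $d\le\gamma_2\gamma_0$. The last inequality in (ii) holds because the entries of $\ell H$ are no larger in absolute value than the cofactors of $M'$.

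For (iv), note that $e_{l_0}$ has cost $2^{\tO(1)}$ with respect to $J$, by \eqref{eqn:costphi} and \eqref{eqn:choice}. Given a representation $qe_{l_0}=M\alpha+\beta$ with $\beta$ supported on $J$, put
\[
p=-(qe_{l_0}-\beta+E\alpha_W).
\]
Since $G_W(qe_{l_0}-\beta)=\alpha_W$, we get $Hp=-\alpha_W$. Therefore $u\cdot p=y\cdot Hp-\lambda\cdot p=q$. The integral and the real representations of $e_{l_0}$ provide the two vectors required in (iv). This proves the claim.

\medskip\noindent\textbf{Describing the block.}
Given $G_J$, $D$ and $D'$, we describe $G_W$ in three stages.

First, we specify $\lambda$, $l_0$, $\rho$, $\gamma$ and the divisor $\ell$ of $x$. As $|x|\le Z^{3n}$, the divisor bound shows that this takes $O(nb/\log n)$ bits.

Second, we specify the restriction of $G_W$ to $\lambda^\perp$. This space is spanned by the vectors $e_l$ with $l\in J$ and the $s-1$ vectors $e_l-\lambda_le_{l_0}$ with $l\in I\setminus\{l_0\}$. The latter have cost $2^{\tO(1)}$ with respect to $J$. By Lemma \ref{lemma:cost}, this stage takes at most $(s-1)h+\tO(a)$ bits.

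Third, we give the position of $H$ in an enumeration of the admissible matrices. Such an enumeration exists, because the vector $p$ can be searched for and all the other conditions are decidable. By Lemma \ref{lemma:count}, this takes
\[
O(nb/\log n)+O(g\log\gamma)+O(a\log\rho)=O(nb/\log n)
\]
bits. We then recover $G_W=(1-HE)^{-1}H$.

Since $\tO(a)=o(n)$, we have shown that
\[
K(G_W\mid G_J,D,D')\le(s-1)h+O(nb/\log n).
\]
Together with \eqref{eqn:choice} and \eqref{eqn:pay}, this gives
\[
sh-\tO(a)\le(s-1)h+\delta+O(nb/\log n),
\]
which is the assertion of Lemma \ref{lemma:compress}. \qed

\end{document}
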